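\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{mainA}{Theorem~\ref{thm:main}}
\newtheorem*{mainB}{Corollary~\ref{cor:fp}}
\newtheorem*{mainC}{Corollary~\ref{cor:selfsim}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\types}{\mathsf{T}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\brAut}{brAut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\st}{st}
\numberwithin{equation}{section}

\begin{document}

\title[Residually finite groups of type $\F_\infty$]{Embedding groups of tree automorphisms into residually finite groups of type $\F_\infty$}
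\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds in a residually finite group of type $\F_\infty$ if and only if it is recursively presented and its elements are separated by a computable sequence of finite quotients. This applies to every finitely presented residually finite group, to every automaton group, and to the braided Grigorchuk group. The overgroup is the first term of a sequence of finitely presented groups, each of which is a wreath product built from the next. We obtain the sequence from Kleene's recursion theorem, and its finite quotients from Wise's theorem on quasiconvex hierarchies.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

In this paper we determine the finitely generated subgroups of residually finite groups of type $\F_\infty$. A countable group is residually finite exactly when it acts faithfully by automorphisms on a locally finite rooted tree. It is of \emph{type $\F_n$} if it is the fundamental group of an aspherical CW complex with finitely many cells of dimension at most $n$, and of \emph{type $\F_\infty$} if this holds for every $n$. Types $\F_1$ and $\F_2$ amount to being finitely generated and finitely presented.

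The best known groups of tree automorphisms have poor finiteness properties, and the usual remedies destroy residual finiteness. The Grigorchuk group is not finitely presented. It has a finitely presented ascending HNN extension \cite{Gri98}, but that group is not residually finite \cite{SW02}. It also lies in R\"over's group of tree almost-automorphisms \cite{Roe99}, which Belk and Matucci proved to be of type $\F_\infty$ \cite{BeM16}. Skipper and Zaremsky \cite{SZ} braided both constructions. They showed that the braided Grigorchuk group is not finitely presented, while the braided R\"over group containing it is of type $\F_\infty$. Groups of R\"over's kind, braided or not, contain an infinite simple subgroup. So it is natural to ask whether type $\F_\infty$ can be reached with automorphisms of a tree in place of almost-automorphisms.

This belongs to a general problem about Higman's theorem \cite{Hig61}, which embeds every finitely generated recursively presented group in a finitely presented one. The question of replacing finite presentability by higher finiteness properties (see \cite[Question~1.3]{FZ26}) was settled recently. Bartholdi and Mikhailov \cite{BaM26} treat each finite dimension, and the preprints \cite{OAIa,OAIb} give a universal group of type $\F_\infty$ and simple overgroups of type $\F_\infty$. These two kinds of overgroup cannot be residually finite: the first has unsolvable word problem, and the second is infinite and simple. In another direction, Kharlampovich, Myasnikov and Sapir \cite{KMS17} asked for a version of Higman's theorem within residually finite groups. Rauzy \cite{Rau21} showed that solvability of the word problem is not a sufficient hypothesis, because residual finiteness must also hold effectively. Our main result is that there is no further obstruction, in any dimension.

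\begin{mainA}
A finitely generated group embeds in a residually finite group of type $\F_\infty$ if and only if it is recursively presented and effectively residually finite.
\end{mainA}

Here \emph{effectively residually finite} means that some algorithm lists homomorphisms to finite groups whose kernels intersect trivially. The hypotheses are easy to check in the following two cases.

\begin{mainB}
Every finitely presented residually finite group embeds in a residually finite group of type $\F_\infty$.
\end{mainB}

\begin{mainC}
Every finitely generated, recursively presented group that is self-similar or braided self-similar embeds in a group of type $\F_\infty$ acting faithfully on a locally finite rooted tree. This includes all automaton groups, such as the Grigorchuk group, and the braided Grigorchuk group.
\end{mainC}

It follows that a residually finite group of type $\F_\infty$ can contain an infinite finitely generated torsion group, and can have infinite rational cohomological dimension (Corollary~\ref{cor:exotic}). We know of no earlier example with either property. A finitely presented infinite residually finite torsion group was recently announced in \cite{OAIc}. Our trees need not be regular, and we do not know whether the Grigorchuk group lies in a self-similar group of type $\F_\infty$.

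The proof has two ingredients. The first is a functor $C$ such that $C(U)$ contains $U$, is of type $\F_{n+1}$ when $U$ is of type $\F_n$ (for $n\ge2$), and is residually finite when $U$ is finitely generated and residually finite. It cancels the obstruction to type $\F_{n+1}$ by means of finitely many commuting and conjugate copies of $U$. This principle goes back to the mitotic groups of Baumslag, Dyer and Heller \cite{BDH80}. We understand related cancellations to be behind \cite{BaM26,OAIa}, and we claim no priority for the idea. The new features of our functor are that it preserves residual finiteness and that it controls word length with no multiplicative loss.

Iterating $C$ gives only finitely many dimensions at a time. The second ingredient is a sequence of finitely presented groups $U_j$ with wreath recursions
\[
U_j\;\cong\; X_j\wr\bigl(C(U_{j+1})\times Q_j\times\Gamma\bigr),
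\]
where $X_j$ and $Q_j$ are finite and $\Gamma$ is a fixed group of type $\F_\infty$. If all the $U_j$ are of type $\F_n$, then these isomorphisms make them all of type $\F_{n+1}$. Finitely generated groups isomorphic to their own wreath products go back to Neumann \cite{Neu86}. To get finite presentations we adapt the self-simulating tilings of Durand, Romashchenko and Shen \cite{DRS12}. Residual finiteness is then proved by an induction on word length, as for contracting self-similar groups.

The paper is arranged as follows. Section~\ref{sec:prelim} contains background. In Section~\ref{sec:C} we construct $C$. In Section~\ref{sec:wreath} we present a wreath product using only a computation that recognizes the relations of its base. In Section~\ref{sec:tower} we build the groups $U_j$ and prove the results above.

\section{Effective groups and blocks}\label{sec:prelim}

As in \cite{SZ}, the acting group of a wreath product goes on the left. For a finite group $X$ we put $X\wr G=X\ltimes G^X$, where conjugation by $\lambda\in X$ carries the coordinate $x$ to the coordinate $\lambda x$. We write $\Res(G)$ for the intersection of the finite index subgroups of $G$.

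\subsection{Effective residual finiteness}

\begin{definition}[Effective]
A finitely generated group $H$ is \emph{effectively residually finite} if an algorithm lists homomorphisms from $H$ to finite groups, each given by its values on the generators, whose kernels intersect trivially. If $H$ is also recursively presented, we call it \emph{effective}.
\end{definition}

Recall that $\Aut(\tree_d)$ is the inverse limit of the iterated permutational wreath products of the symmetric group $S_d$. Using the braid group $B_d$ instead gives the group $\brAut(\tree_d)$ of \cite{SZ}. An element $f$ of either group decomposes as $\phi(f)(f_1,\dots,f_d)$, with $\phi(f)$ in $S_d$ or $B_d$. A subgroup is \emph{self-similar}, respectively \emph{braided self-similar}, if it contains the $f_i$ whenever it contains $f$.

\begin{lemma}\label{lem:effective}
The following groups are effective:
\begin{enumerate}
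\item finitely presented residually finite groups;
\item finitely generated subgroups and finite direct products of effective groups;
\item finitely generated recursively presented groups that are self-similar or braided self-similar.
\end{enumerate}
\end{lemma}

\begin{proof}
From a finite presentation one can list all homomorphisms to finite groups, which gives (1). Part (2) is clear. For (3), express the $f_i$ of each generator $f$ as words in the generators. From this finite information we can compute the images of the generators in the $n$th iterated wreath product. That wreath product has a finite presentation computable from $n$. It is residually finite, being finite or virtually a direct product of pure braid groups. List all its homomorphisms to finite groups, for all $n$.
\end{proof}

\subsection{Blocks}

Throughout, $S=\SL_5(\mathbb F_2)$. We use only that $S$ is a non-abelian finite simple group with trivial Schur multiplier. Fix $1\ne s_0\in S$.

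\begin{definition}[Block]
A \emph{block} in a group $L$ is a homomorphism $S\to L$. Two homomorphisms $a,b$ into $L$ \emph{commute} if their images commute. If they also have the same domain, then $ab$ denotes their pointwise product, which is again a homomorphism.
\end{definition}

\begin{lemma}\label{lem:central}
Let $a,b$ be homomorphisms from a perfect group to $L$. If they agree modulo the center $Z(L)$ then they agree, and if they commute modulo $Z(L)$ then they commute. Every block in $L/Z(L)$ lifts to a block in $L$.
\end{lemma}

\begin{proof}
In the first case $u\mapsto a(u)^{-1}b(u)$ is a homomorphism to $Z(L)$, so it is trivial. In the second case apply this to $b$ and its conjugates by the $a(u)$. The last statement holds because central extensions of $S$ split.
\end{proof}

We will need to generate stable letters by blocks. Suppose $t_1,\dots,t_r\in G$ map to a basis under some homomorphism $G\to\Z^r$. Let $G^+$ be obtained from $G$ by amalgamating, for each $i$, a copy $\alpha_i(S)*\beta_i(S)$ of $S*S$ along $t_i=\alpha_i(s_0)\beta_i(s_0)$.

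\begin{lemma}\label{lem:plus}
If $G$ is residually finite then so is $G^+$.
\end{lemma}

\begin{proof}
By induction we may assume $r=1$. Write $t=t_1$, and take a non-trivial element of $G^+$ in reduced form. The subgroup $\langle t\rangle$ is a retract of $G$, so it is separable. Choose a finite quotient $\overline G$ of $G$ in which the syllables from $G\setminus\langle t\rangle$ stay outside $\langle t\rangle$, and in which our element survives if it lies in $\langle t\rangle$. Let $p$ be the order of $t$ in $\overline G$.

Cyclic subgroups of the virtually free group $S*S$ are separable. So $S*S$ has a finite quotient in which the remaining syllables stay outside $\langle t\rangle$ and the order $p'$ of $t$ is a multiple of $p$. Replace $\overline G$ by the image of $G$ in $\overline G\times\Z/p'$. Now $G^+$ maps to an amalgam of two finite groups over $\Z/p'$. Our element survives in this amalgam, which is residually finite.
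\end{proof}

\section{Gaining one finiteness property}\label{sec:C}

\subsection{The construction}

Let $\Theta$ be the incidence graph of the projective plane over $\mathbb F_7$. It is $8$-regular and bipartite, of girth $6$, with vertex set $W=W^+\sqcup W^-$. A regular bipartite graph is a union of disjoint perfect matchings, so its edges can be divided into two $4$-regular spanning subgraphs. Let $\Theta_1$ be the edge set of the first. Let $\Theta_2$ be the edge set of the second together with one new edge $e_0$, which joins a vertex of $W^+$ to a new vertex outside $W$. For $w\in W$ let $\st_i(w)$ be the set of edges of $\Theta_i$ at $w$. A \emph{clique} is a non-empty subset of some $\st_i(w)$.

Let $U$ be a group. For $i=1,2$ let $P_i(U)$ be the graph product of copies $v_e(U)$, for $e\in\Theta_i$, in which two copies commute if their edges meet. For a clique $J$ put $v_J=\prod_{e\in J}v_e$. Let $\Pi(U)$ be the free product of copies $\kappa_w(U)$, for $w\in W$, and map it to $P_i(U)$ by $\kappa_w\mapsto v_{\st_i(w)}$.

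Let $\Omega$ be a symmetric generating set of $U$, possibly infinite. We measure word length in $U$ using $\Omega$, in $\Pi(U)$ using the $\kappa_w(\omega)$, and in $P_i(U)$ using all the $v_J(\omega)$, where $\omega\in\Omega$ and $J\subseteq\Theta_i$ is a clique.

\begin{lemma}\label{lem:isometric}
The maps $\Pi(U)\to P_i(U)$ and $v_e\colon U\to P_i(U)$ preserve length. In particular they are injective. Every syllable in a reduced word for $g\in P_i(U)$ has length at most $|g|$.
\end{lemma}

\begin{proof}
We use the normal form theorem for graph products \cite{Gre90}. A word in syllables $v_e(u)$ can be reduced by swapping adjacent syllables from commuting copies, merging adjacent syllables from the same copy, and deleting trivial syllables. The result is unique up to swaps.

A \emph{chain} in a reduced word is a subsequence of syllables in which consecutive terms belong to disjoint edges. Its \emph{weight} is the sum of the lengths of its syllables. Swaps preserve chains, so we can define $\nu(g)$ to be the largest weight of a chain in a reduced word for $g$.

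We claim that $\nu(g)\le|g|$. A generator has the form $\prod_{e\in\st_i(w)}v_e(c_e)$ with $|c_e|\le1$. Write $g=g'\prod_{e\in\st_i(w)}v_e(a_e)$, where no reduced word for $g'$ ends in a syllable belonging to $\st_i(w)$. Right multiplication by our generator replaces $a_e$ by $a_ec_e$. Both expressions are reduced once trivial syllables are omitted. A chain uses at most one of the final syllables, so $\nu$ grows by at most $1$. This proves the claim, and with it the statements about $v_e$ and about syllables.

Now let $z=\kappa_{w_1}(u_1)\cdots\kappa_{w_r}(u_r)$ be reduced in $\Pi(U)$. Choose edges $f_k\in\st_i(w_k)$ in turn, so that $f_k$ is disjoint from $f_{k-1}$ and does not contain $w_{k+1}$. This is possible because $w_k\notin f_{k-1}$, so at most three edges at $w_k$ are excluded. Expand the image of $z$ into syllables, and mark the syllable $v_{f_k}(u_k)$ in its $k$th factor.

Any other syllable belonging to $f_k$ comes from a factor with index at least $k+2$ or at most $k-2$. It is therefore separated from the $k$th marked syllable by a marked syllable that neither can be swapped with. This persists during reduction, so no marked syllable is ever merged. The marked syllables thus form a chain of weight $\sum|u_k|=|z|$, and the image of $z$ has length at least $|z|$. The reverse inequality is clear.
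\end{proof}

\begin{definition}[The functor $C$]
Put $C_0(U)=P_1(U)*_{\Pi(U)}P_2(U)$. Let $C_1(U)$ be its multiple HNN extension with a stable letter $t_e$ for each edge $e\ne e_0$, and relations
\[
t_e\,v_{e_0}(u)\,t_e^{-1}=v_e(u)\qquad(u\in U).
\]
Finally put $C(U)=C_1(U)^+$, with $t_e=\alpha_e(s_0)\beta_e(s_0)$.
\end{definition}

This is functorial in $U$, and $v_{e_0}$ embeds $U$ in $C(U)$. We extend length to $C_1(U)$ and $C(U)$ by counting only the letters $v_J(\omega)$. Thus the $t_e$ and the elements of $\alpha_e(S)$ and $\beta_e(S)$ have length $0$.

\subsection{Short elements survive}

\begin{definition}[$\ell$-faithful]
Let $\ell\ge0$. A homomorphism from a group with a length function is \emph{$\ell$-faithful} if its kernel contains no non-trivial element of length at most $\ell$.
\end{definition}

\begin{lemma}\label{lem:gog}
Let $f\colon G\to\overline G$ be induced by compatible homomorphisms between the vertex and edge groups of two graphs of groups with the same underlying graph. Suppose the vertex groups $G_v$ carry symmetric subadditive length functions, and extend these to $G$ by giving stable letters length $0$. Assume:
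\begin{enumerate}
\item each map $G_v\to\overline G_v$ is $\ell$-faithful;
\item if $g\in G_v$ maps into an incident edge group $\overline G_e$, then some $z\in G_e$ has the same image as $g$ and has length at most $|g|$ at both ends of $e$.
\end{enumerate}
Then $f$ is $\ell$-faithful.
\end{lemma}

\begin{proof}
Up to conjugacy, an element of $\ker f$ of length at most $\ell$ is given by a cyclic word $e_1g_1\cdots e_rg_r$, where the $e_k$ form a closed edge path and $\sum|g_k|\le\ell$. We show that it is trivial by induction on $r$. If there are no edges, this is (1).

Otherwise the word traces a closed path in the Bass--Serre tree of $\overline G$. The image of this path has at least two leaves, so the path backtracks in at least two places. At one of them $|g_k|\le\ell/2$. There $e_{k+1}$ is the reverse of $e_k$ and $f(g_k)$ lies in the edge group, so we can choose $z$ as in (2). Then $g_kz^{-1}$ has length at most $\ell$, and $g_k=z$ by (1). Replacing $e_kg_ke_{k+1}$ by $z$ lowers $r$ and does not raise the total length.
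\end{proof}

\begin{proposition}\label{prop:faithful}
If an epimorphism $U\to\overline U$ is $\ell$-faithful, then so is $C(U)\to C(\overline U)$.
\end{proposition}

\begin{proof}
Generate $\overline U$ by the image of $\Omega$. By Lemma~\ref{lem:isometric}, a reduced word for an element of length at most $\ell$ in $P_i(U)$ stays reduced in $P_i(\overline U)$. So $P_i(U)\to P_i(\overline U)$ is $\ell$-faithful.

Now $C_1(U)$ is the fundamental group of a graph of groups with vertex groups $P_1(U)$ and $P_2(U)$, and edge groups $\Pi(U)$ and copies of $U$. Condition (2) of Lemma~\ref{lem:gog} holds: apply Lemma~\ref{lem:isometric} to $\overline U$, and lift a shortest word in the edge group. Hence $C_1(U)\to C_1(\overline U)$ is $\ell$-faithful. Apply Lemma~\ref{lem:gog} once more to pass to $C(U)$. This time all elements of the edge groups have length $0$.
\end{proof}

\subsection{Residual finiteness}

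Let $\mathcal{QVH}$ be the smallest class of hyperbolic groups that contains the trivial group and is closed under passing to finite index overgroups, and to hyperbolic amalgams and HNN extensions in which the edge group is quasiconvex.

\begin{cit}[{\cite[Theorem~13.3]{Wis21}, \cite[Theorem~10.2]{AGM16}}]\label{cit:wise}
Every group in $\mathcal{QVH}$ is virtually special, and hence residually finite.
\end{cit}

\begin{proposition}\label{prop:Crf}
If $U$ is finitely generated and residually finite, then $C(U)$ is residually finite. If $U$ is effective, then so is $C(U)$.
\end{proposition}

\begin{proof}
First let $U$ be finite. We show that $C_0(U)$ is hyperbolic. Form a bipartite graph $I$ as follows. Its \emph{small} vertices are the symbols $v_e$ and $\kappa_w$, each with group $U$. Its \emph{large} vertices are the pairs $(i,w)$, with group $U^{\st_i(w)}$. Join $(i,w)$ to $\kappa_w$, included as the diagonal, and to each $v_e$ with $e\in\st_i(w)$, included as a factor. Cone off $I$ by a vertex with trivial group. The result is a simple complex of finite groups over a contractible $2$-complex, and its direct limit is $C_0(U)$.

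We check the links in the local developments. At the cone point the link is $I$. A cycle in $I$ projects to a non-trivial closed walk in $\Theta$ without repeated edges, so $I$ has girth at least $12$. At a small vertex the link is complete bipartite, of girth at least $4$. At a large vertex it is the incidence graph of the elements of $U^{\st_i(w)}$ and the cosets of the factors and the diagonal. There are at least four factors, so a product of non-trivial elements from two or three distinct such subgroups is non-trivial. This link therefore has girth at least $8$.

Give each triangle the hyperbolic metric with angles $\pi/6$, $\pi/2$ and $\pi/4$ at these three kinds of vertices. By \cite[Theorem~II.12.28]{BH99}, $C_0(U)$ acts properly and cocompactly on a $\mathrm{CAT}(-1)$ complex. So it is hyperbolic.

By Lemma~\ref{lem:isometric}, moving an element of $\Pi(U)$ across the amalgam does not change its length. Hence $\Pi(U)$ and the $P_i(U)$ are undistorted in $C_0(U)$, and so quasiconvex. A graph product of finitely many finite groups is either finite or an amalgam of smaller graph products over a smaller graph product, all three being retracts. By induction $P_i(U)\in\mathcal{QVH}$, and hence $C_0(U)\in\mathcal{QVH}$. Citation~\ref{cit:wise} shows that $C_0(U)$ is residually finite. HNN extensions over finite subgroups preserve residual finiteness \cite{BT78}, so Lemma~\ref{lem:plus} shows that $C(U)$ is residually finite.

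In general, take $\Omega$ finite. For each $\ell$ some finite quotient $U\to\overline U$ is $\ell$-faithful. By Proposition~\ref{prop:faithful} the residually finite groups $C(\overline U)$ separate the elements of $C(U)$.

If $U$ is effective, then $C(U)$ is clearly recursively presented. Let $\overline U$ run through the images of $U$ in the products of the first $k$ listed finite groups. For each of these, compute a finite presentation of $C(\overline U)$ and list its finite quotients. This shows that $C(U)$ is effective.
\end{proof}

\subsection{Finiteness properties}

\begin{proposition}\label{prop:gain}
If $U$ is of type $\F_n$ with $n\ge2$, then $C(U)$ is of type $\F_{n+1}$.
\end{proposition}

\begin{proof}
For a group $G$ of type $\F_n$, choose a free $\Z G$-resolution of $\Z$ that is finitely generated through degree $n$, and let $Z_n(G)$ be its module of $n$-cycles. Then $G$ is of type $\F_{n+1}$ if $Z_n(G)$ is finitely generated \cite[Chapter~VIII]{Bro82}.

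For two additive maps into $Z_n(G)$, write $\phi\approx\phi'$ if the image of $\phi-\phi'$ lies in a finitely generated $\Z G$-submodule of $Z_n(G)$. A homomorphism $f\colon U\to G$ induces an equivariant chain map, and so a map $f_\#\colon Z_n(U)\to Z_n(G)$. Two choices differ by $\partial h$, where $h$ is an equivariant homotopy defined on the finitely generated module of $n$-chains. Hence $f_\#$ is well defined and functorial up to $\approx$. The conjugate of $f$ by $t\in G$ induces $t\cdot f_\#$.

We claim that for commuting $f,g\colon U\to G$ we have
\begin{equation}\label{eq:add}
(fg)_\#\approx f_\#+g_\#.
\end{equation}
Let $M_*$ be the resolution for $U$, with $M_0=\Z U$ and augmentation $\varepsilon$, and use $M_*\otimes M_*$ for $U\times U$. The submodule
\[
B=\partial\Bigl(\bigoplus_{1\le i\le n}M_i\otimes M_{n+1-i}\Bigr)
\]
of $Z_n(U\times U)$ is finitely generated, and the projections $1\otimes\varepsilon$ and $\varepsilon\otimes1$ kill it. For $z\in Z_n(U)$ and $a\in M_0$ we have $z\otimes a\equiv\varepsilon(a)\,z\otimes1$ modulo $B$, and symmetrically. So each $n$-cycle is congruent modulo $B$ to some $z_1\otimes1+1\otimes z_2$, and $z_1,z_2$ must be its two projections. Thus the diagonal $U\to U\times U$ induces, up to $\approx$, the sum of the maps induced by the two inclusions. Composing with $(u,u')\mapsto f(u)g(u')$ gives \eqref{eq:add}.

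Next we build a classifying space for $G=C(U)$. Start with one for $U$, say $BU$, with one vertex and finite $n$-skeleton. The union of the subproducts $(BU)^J$ over the cliques $J\subseteq\Theta_i$ is a classifying space for $P_i(U)$ \cite{Dav12}, and a wedge of copies of $BU$ is one for $\Pi(U)$. Assemble these into graphs of spaces, using spaces of finite type for $S*S$ and $\Z$. The result has finite $n$-skeleton, and all but finitely many of its $(n+1)$-cells lie in the copies of $BU$ belonging to the $v_e$. Therefore $Z_n(G)$ is generated by finitely many elements together with the images of the $(v_e)_\#$.

It remains to show that $(v_e)_\#\approx0$ for all $e$. By \eqref{eq:add} we have $(\kappa_w)_\#\approx\sum_{e\in\st_i(w)}(v_e)_\#$ for $i=1,2$. Every edge except $e_0$ has one end in $W^+$ and one in $W^-$. Using $i=1$ and then $i=2$ gives
\begin{equation}\label{eq:cancel}
0\;\approx\sum_{w\in W^+}(\kappa_w)_\#-\sum_{w\in W^-}(\kappa_w)_\#\;\approx\;(v_{e_0})_\#.
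\end{equation}
Each $v_e$ is conjugate to $v_{e_0}$, so we are done.
\end{proof}

\begin{lemma}\label{lem:superperfect}
If $U$ is finitely generated, then $C(U)$ is generated by finitely many blocks. If $U$ is perfect, then $H_2(C(U);\Z)=0$.
\end{lemma}

\begin{proof}
Killing the blocks $\alpha_e$ and $\beta_e$ identifies all the $v_e$ with a single map $v$. At the end of $e_0$ in $W^+$ the amalgamation then reads $v(u)^4=v(u)^5$, so the quotient is trivial. Thus the conjugates of these blocks generate $C(U)$. If $U$ is finitely generated then so is $C(U)$, and finitely many conjugates suffice.

Now let $U$ be perfect. Write $C(U)=G/N$, where $G$ is the free product of all the $v_e(U)$, $\alpha_e(S)$ and $\beta_e(S)$. The defining relations of $C(U)$ say that certain homomorphisms from $U$ commute or agree. By Lemma~\ref{lem:central} they already hold in $G/[N,G]$, so $N=[N,G]$. The five-term exact sequence shows that $H_2(C(U))$ is generated by the images of $H_2(U)$ under the $v_e$. By the K\"unneth formula, \eqref{eq:add} holds as an equality on $H_2$. The computation \eqref{eq:cancel} now shows that these images vanish.
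\end{proof}

\section{Presenting wreath products}\label{sec:wreath}

\subsection{Block presentations}

Fix an integer $q\ge4$.

\begin{definition}[Type, block presentation]
A \emph{type} is one of the following conditions on a tuple $(a_1,\dots,a_q)$ of blocks:
\begin{itemize}
\item \emph{equality}: $a_1=\dots=a_q$;
\item \emph{product}: $a_1$ and $a_2$ commute, and $a_3=a_1a_2$;
\item \emph{conjugation}, one for each $s,s'\in S$: $a_4=\gamma a_3\gamma^{-1}$, where $\gamma=a_1(s)a_2(s')$.
\end{itemize}
Let $\types$ be the finite set of types. A \emph{block presentation} consists of a finite set of \emph{names} and a set of \emph{relations}, each of which is a type together with a $q$-tuple of names. It presents the free product of copies of $S$ indexed by the names, modulo the stated conditions.
\end{definition}

Such a group is finitely presented in the usual sense. We use the same symbol for a name and its block. Unused entries of a tuple are filled by repeating a name, according to some fixed convention. Two blocks can be declared to commute using $|S|$ conjugation relations. A block can be declared trivial by making it commute with itself. By Lemma~\ref{lem:central}, a tuple of blocks in $L$ that satisfies a type modulo $Z(L)$ satisfies it in $L$.

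For $\tau\in\types$, let $A_\tau$ be the group generated by blocks $g_{\tau,1},\dots,g_{\tau,q}$ subject only to $\tau$. It is $S$, or $(S\times S)*S^{*(q-3)}$, or $S^{*(q-1)}$. Each $g_{\tau,k}$ is injective.

\subsection{The shadow group}

The following group will record, in a residually finite way, which relations are being used at a coordinate of a wreath product.

\begin{definition}[Shadow group]
Let $\Gamma_0$ be the free product of all the $A_\tau$ and of $q$ further copies of $S$, given by blocks $g_1,\dots,g_q$. Let $\Gamma_1$ be its HNN extension with stable letters $t_{\tau,k}$ conjugating $g_k$ to $g_{\tau,k}$. The \emph{shadow group} is $\Gamma=\Gamma_1^+$, with $t_{\tau,k}=\alpha_{\tau,k}(s_0)\beta_{\tau,k}(s_0)$.
\end{definition}

The group $\Gamma_1$ is finitely generated and virtually free. So $\Gamma$ is of type $\F_\infty$, and it is residually finite by Lemma~\ref{lem:plus}. It contains $\Gamma_0$. It has an evident block presentation with set of names $\mathcal G=\{g_k,g_{\tau,k},\alpha_{\tau,k},\beta_{\tau,k}\}$.

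Let $\mathcal N$ be $\mathcal G$ together with new names $y_k$ and $y_{\tau,k}$. For $\theta\subseteq\types$, let $\mathcal L(\theta)$ be the following set of block relations on $\mathcal N$:
\begin{enumerate}
\item[(L1)] the relations of $\Gamma$;
\item[(L2)] each $g_k(s)^{-1}y_k(s)$ centralizes each block in $\mathcal G$;
\item[(L3)] for $\tau\in\theta$, we have $y_{\tau,k}=t_{\tau,k}\,y_k\,t_{\tau,k}^{-1}$, and $(y_{\tau,1},\dots,y_{\tau,q})$ satisfies $\tau$;
\item[(L4)] for $\tau\notin\theta$, the $y_{\tau,k}$ are trivial.
\end{enumerate}

\begin{lemma}\label{lem:local}
The families of blocks in a group $L$ that satisfy $\mathcal L(\theta)$ are exactly those obtained as follows. Take a homomorphism $\Gamma\to L$, and blocks $a_1,\dots,a_q$ that centralize its image and satisfy every type in $\theta$. Then put
\[
y_k=g_ka_k,\qquad y_{\tau,k}=g_{\tau,k}a_k\quad(\tau\in\theta),\qquad y_{\tau,k}=1\quad(\tau\notin\theta).
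\]
\end{lemma}

\begin{proof}
Given a family satisfying $\mathcal L(\theta)$, put $a_k(s)=g_k(s)^{-1}y_k(s)$. By (L2) these elements centralize the image of $\Gamma$, which implies that $a_k$ is a homomorphism. By (L3), $y_{\tau,k}=g_{\tau,k}a_k$ for $\tau\in\theta$. The value of a relator of $A_\tau$ on $(y_{\tau,k})_k$ is the product of its values on $(g_{\tau,k})_k$ and on $(a_k)_k$, and the first of these is trivial. So $(y_{\tau,k})_k$ satisfies $\tau$ if and only if $(a_k)_k$ does. The converse follows in the same way.
\end{proof}

\subsection{Local descriptions}

Let $X=(S^m)^q$, a finite group with $qm$ coordinates in $S$. For $x\in X$ we call $x_k\in S^m$ its $k$th \emph{register}. Let $\mathcal D$ be a block presentation of a group $D$ whose set of names is $S^m$. It is determined by the sets
\[
\theta(x)=\{\tau\in\types\mid(\tau;x_1,\dots,x_q)\text{ is a relation of }\mathcal D\}\qquad(x\in X).
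\]
We assume that $\theta(i,\dots,i)$ contains the equality type for every name $i$. We also fix a point $x^*\in X$.

\begin{definition}[Local description]
Let $Y$ be a finite product of finite sets whose first $qm$ factors, the \emph{input coordinates}, are the factors of $X$. Let $\mathcal E$ be the family of subsets of $Y$ that depend on at most four coordinates. A \emph{local description} of $(\mathcal D,x^*)$ consists of $Y$ and the following data.
\begin{itemize}
\item A family of \emph{forbidden} sets in $\mathcal E$, such that the points in no forbidden set project bijectively to $X$. We identify $X$ with this set of points.
\item A partition of $Y$ into sets $Y_\theta\in\mathcal E$, for $\theta\subseteq\types$, such that $x\in Y_{\theta(x)}$ for all $x\in X$.
\item A set $Y_*\in\mathcal E$ with $Y_*\cap X=\{x^*\}$.
\end{itemize}
\end{definition}

One should think of the non-input coordinates as the steps of a computation of $\theta(x)$. A \emph{slice} is a subset of $Y$ defined by fixing one coordinate.

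From a local description we form a block presentation $\mathcal P$. Its names are $n[E]$ for $n\in\mathcal N$ and $E\in\mathcal E$, a name $\rho_p$ for each input coordinate $p$, and $h_1,\dots,h_q$. Its relations say:
\begin{enumerate}
\item[(P1)] $n[E]$ and $n'[E']$ commute if $E\cap E'=\varnothing$;
\item[(P2)] $n[E\sqcup E']=n[E]\,n[E']$ if all three sets lie in $\mathcal E$;
\item[(P3)] $n[E]$ is trivial if $E$ is forbidden;
\item[(P4)] the family $(n[Y_\theta])_{n\in\mathcal N}$ satisfies $\mathcal L(\theta)$, for each $\theta$;
\item[(P5)] distinct $\rho_p$ commute;
\item[(P6)] $\rho_p(s)\,n[E]\,\rho_p(s)^{-1}=n[sE]$ for each slice $E$ of an input coordinate, where $s$ acts on coordinate $p$ by left multiplication, provided that $n\in\mathcal G$, or that $n=y_k$ and $p$ lies outside the $k$th register;
\item[(P7)] $g_k[Y_*]$ and $h_k$ commute, and $y_k[Y_*]=g_k[Y_*]\,h_k$.
\end{enumerate}

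For $x\in X$, let $(n^x)_{n\in\mathcal N}$ be the family of blocks in $D\times\Gamma$ given by Lemma~\ref{lem:local}, for $\theta=\theta(x)$, the inclusion of $\Gamma$, and $a_k=x_k$.

\begin{proposition}\label{prop:wreath}
Let $U$ be the group presented by $\mathcal P$. There is an isomorphism
\[
\psi\colon U\to X\wr(D\times\Gamma)
\]
with the following values. The block $\rho_p$ goes to the $p$th factor of $X$. The block $n[E]$ goes to the block in the base group with coordinate $n^x$ at each $x\in E\cap X$, and trivial elsewhere. The block $h_k$ goes to the block $x^*_k$ of $D$, placed at the coordinate $x^*$.
\end{proposition}

\begin{proof}
These values satisfy (P1)--(P7), so $\psi$ is a homomorphism. Since $S$ is perfect, taking commutators shows that $S^X$ is generated by the diagonal copies of $S$ over the slices of input coordinates. Hence the image of $\psi$ contains each $n^x$ placed at $x$ alone. It also contains $X$, so $\psi$ is onto. We construct a left inverse in three steps.

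\textbf{Splitting into coordinates.} Let $L\le U$ be generated by the $n[E]$. It is perfect, so $\overline L=L/Z(L)$ has trivial center by Gr\"un's lemma. If $E$ depends on at most three coordinates and $E'$ is a slice, then (P1) and (P2) give
\[
\bigl[\,n[E](s),\,n[E'](s')\,\bigr]=n[E\cap E']([s,s']).
\]
Together with (P2), this shows that the blocks $n[E]$ with $E$ a slice generate $L$.

For a coordinate $p$ and a value $c$, let $\overline L_{p,c}\le\overline L$ be generated by the $n[E]$ with $E$ contained in the corresponding slice. For fixed $p$ these subgroups commute by (P1). They generate $\overline L$, since (P2) splits every slice according to the value of $p$. As $\overline L$ is centerless, it is their direct product.

A direct factor $N$ of the perfect group $\overline L$ satisfies $N=[N,\overline L]=\prod_c[N,\overline L_{p,c}]$, and therefore $N=\prod_c(N\cap\overline L_{p,c})$. Applying this to one coordinate after another, we get a direct decomposition
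\[
\overline L=\prod_{z\in Y}\overline L_z,\qquad\overline L_z=\bigcap_p\overline L_{p,z_p}.
\]
Let $n_z$ be the lift to $L$ of the $z$-component of $n[Y]$, as in Lemma~\ref{lem:central}.

If $E$ is an intersection of at most four slices, then the $z$-component of $n[E]$ is trivial for $z\notin E$. It follows from (P2) that, for any $E\in\mathcal E$, the $z$-component of $n[E]$ is that of $n[Y]$ if $z\in E$, and is trivial otherwise. Lemma~\ref{lem:central} now gives the following facts in $L$ itself. The blocks $n_z$ and $n'_{z'}$ commute for $z\ne z'$. By (P3), $n_z$ is trivial for $z\notin X$. We have
\begin{equation}\label{eq:atoms}
n[E]=\prod_{x\in E\cap X}n_x.
\end{equation}
Finally, by (P4), the family $(n_x)_{n\in\mathcal N}$ satisfies $\mathcal L(\theta(x))$ for each $x\in X$.

Let $L_x$ be the subgroup generated by this family. Lemma~\ref{lem:local} gives a homomorphism $\gamma_x\colon\Gamma\to L_x$, and blocks $a_{1,x},\dots,a_{q,x}$ in $L_x$ that commute with $\gamma_x$ and satisfy the types in $\theta(x)$.

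\textbf{Comparing coordinates.} By (P5) the $\rho_p$ define a homomorphism $X\to U$, which we suppress from the notation. Let $p$ and $n$ be as in (P6), and let $\lambda=\rho_p(s)$. The two homomorphisms $S^X\to U$ given by
\[
(s_x)_x\mapsto\lambda\Bigl(\prod_xn_x(s_x)\Bigr)\lambda^{-1}\qquad\text{and}\qquad(s_x)_x\mapsto\prod_xn_{\lambda x}(s_x)
\]
agree on the diagonal copies of $S$ over slices, so they are equal. Consequently $\lambda\gamma_x\lambda^{-1}=\gamma_{\lambda x}$ for all $\lambda\in X$, and $\lambda a_{k,x}\lambda^{-1}=a_{k,\lambda x}$ whenever the $k$th register of $\lambda$ is trivial.

Thus $x^{-1}a_{k,x}x$ depends only on $k$ and on $i=x_k$. The equality relation at $(i,\dots,i)$ shows that it does not depend on $k$. Call this block $b_i$.

\textbf{The inverse map.} For each $x$, the tuple $(b_{x_1},\dots,b_{x_q})$ is conjugate to $(a_{1,x},\dots,a_{q,x})$. So it satisfies the types in $\theta(x)$, and it commutes with $x^{-1}\gamma_xx=\gamma_1$. Hence the $b_i$ and $\gamma_1$ define a homomorphism $\sigma\colon D\times\Gamma\to U$.

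We claim that $\sigma$ commutes with $\lambda\sigma\lambda^{-1}$ for $1\ne\lambda\in X$. Given names $i$ and $i'$, choose $x$ with $x_1=i$ and $(x\lambda)_2=i'$. Conjugation by $x$ carries $b_i$ and $\gamma_1$ into $L_x$, and it carries $\lambda b_{i'}\lambda^{-1}$ and $\lambda\gamma_1\lambda^{-1}$ into $L_{x\lambda}$. These two subgroups commute, which proves the claim.

So $\sigma$ and $X\to U$ combine to a homomorphism $X\wr(D\times\Gamma)\to U$. It sends the block $n^x$ placed at $x$ to $n_x$. By \eqref{eq:atoms} and (P7) it is a left inverse of $\psi$.
\end{proof}

\section{A tower of wreath recursions}\label{sec:tower}

We now prove the main result.

\begin{theorem}\label{thm:main}
A finitely generated group embeds in a residually finite group of type $\F_\infty$ if and only if it is recursively presented and effectively residually finite.
\end{theorem}

The conditions are necessary by Lemma~\ref{lem:effective}. For the converse, fix an effective group $H$.

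\subsection{Preparing the subgroup}

Put $K=C(C(H))$, which contains $H$. By Proposition~\ref{prop:Crf} and Lemma~\ref{lem:superperfect}, $K$ is effective, it is generated by finitely many blocks, and $H_2(K;\Z)=0$. Choose $q\ge4$ and write $K=\Phi/N$, where $\Phi=S^{*q}$ is generated by blocks $h_1,\dots,h_q$. The five-term exact sequence gives $N=[N,\Phi]$. We use this value of $q$ in Section~\ref{sec:wreath}.

For a finite set $R$ of words in $\Phi$, define a block presentation $\mathcal W(R)$ as follows. Start with the names $h_k$. For each $r\in R$ and each $k$, add a name for $r'h_k{r'}^{-1}$ for every non-empty suffix $r'$ of $r$, defined from the preceding one by a conjugation relation. Then impose $rh_kr^{-1}=h_k$. This presents $\Phi/[\langle\!\langle R\rangle\!\rangle,\Phi]$.

Since $K$ is effective, there are finite sets of words $R_j$ and $R_j'$, computable in time polynomial in $j$, with the following properties:
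\begin{itemize}
\item the $R_j$ increase, and their union normally generates $N$;
\item the normal closures $N_j$ of the $R_j'$ have finite index in $\Phi$, decrease, and intersect in $N$.
\end{itemize}
Indeed, computable sequences of this kind exist by definition. To get the time bound, run the algorithms producing them for $j$ steps and use their latest outputs, starting from $R_0=\varnothing$ and $N_0=\Phi$.

Let $Q_j=\Phi/[N_j,\Phi]$ be the group presented by $\mathcal W(R_j')$. It is perfect and its center has finite index, so it is finite by Schur's theorem. Since
\[
N=[N,\Phi]\le[N_j,\Phi]\le N_j,
\]
we get epimorphisms $\pi_j\colon K\to Q_j$, and each non-trivial element of $K$ survives under $\pi_j$ for all large $j$.

\subsection{A machine that describes its own tower}

We use deterministic one-tape Turing machines over a fixed tape alphabet. The alphabet contains $S$, and an answer symbol for each pair $(\theta,\epsilon)$ with $\theta\subseteq\types$ and $\epsilon\in\{0,1\}$. A machine leaves its answer in the first tape cell. Any other symbol there is read as $(\varnothing,0)$. Put $m_j=j^2$ and $X_j=(S^{m_j})^q$. Note that the length of an input $x\in X_j$ determines $j$.

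\textbf{The presentation $\mathcal P_j(M)$.} Let $M$ be a machine, and let $j$ be large enough that $2^j>qm_j$. Let $Y$ have the $qm_j$ input coordinates, and one more coordinate for each cell of a $2^j\times2^j$ space-time diagram of $M$. The value of a cell is a tape symbol, possibly together with a state.

The correct value of a cell in the first row depends on at most one input coordinate. The correct value of any other cell is a function of at most three cells in the preceding row. Here halting configurations persist, and we extend this function arbitrarily to impossible triples. For each cell, forbid the set of points of $Y$ at which its value is incorrect. Each input then has exactly one extension lying in no forbidden set.

Read an answer $(\theta,\epsilon)$ from the first cell of the last row. Let $Y_\theta$ be the set where its first entry is $\theta$, and let $Y_*$ be the set where $\epsilon=1$. Let $\mathcal P_j(M)$ be the block presentation (P1)--(P7) formed from these data, and let $U_j(M)$ be the group it presents. This makes sense whatever $M$ does.

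\textbf{The presentation $\mathcal D_j(M)$.} Let $\mathcal P'$ be the union of $\mathcal P_{j+1}(M)$ and $\mathcal W(R_j)$, sharing only the names $h_k$. It presents a quotient $U'_{j+1}(M)$ of $U_{j+1}(M)$.

Take names $v_J(n)$, for all cliques $J$ and all names $n$ of $\mathcal P'$, together with the $\alpha_e$ and $\beta_e$. Impose the following relations:
\begin{itemize}
\item for each edge $e$, the $v_e(n)$ satisfy $\mathcal P'$;
\item $v_e(n)$ and $v_{e'}(n')$ commute if $e\ne e'$ lie in a common clique;
\item $v_{J\sqcup J'}(n)=v_J(n)\,v_{J'}(n)$ whenever $J\sqcup J'$ is a clique;
\item $v_{\st_1(w)}(n)=v_{\st_2(w)}(n)$ for $w\in W$, and $t_e\,v_{e_0}(n)\,t_e^{-1}=v_e(n)$ for $e\ne e_0$.
\end{itemize}
This is a block presentation of $C(U'_{j+1}(M))$.

Add a disjoint copy of $\mathcal W(R_j')$, with $h_k$ renamed $\overline h_k$, and make its names commute with the previous ones. Add further names $\widehat h_k=v_{e_0}(h_k)\,\overline h_k$. We now have a block presentation of
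\[
D_j(M)=C\bigl(U'_{j+1}(M)\bigr)\times Q_j.
\]

A set $E$ occurring in a name of $\mathcal P_{j+1}(M)$ is specified by the addresses of the at most four coordinates on which it depends, and a truth table. So each of our names has a code of length $O(j)$, with a constant depending on $M$. For large $j$ we can therefore pad the codes to elements of $S^{m_j}$. Declare the unused elements of $S^{m_j}$ to be trivial names, and add the equality relation $(i,\dots,i)$ for every name $i$. Call the result $\mathcal D_j(M)$, and put $x^*=(\widehat h_1,\dots,\widehat h_q)\in X_j$.

\begin{proposition}\label{prop:fixed}
There are a machine $M$ and an integer $j_0$ such that, for all $j\ge j_0$, the data defining $\mathcal P_j(M)$ form a local description of $(\mathcal D_j(M),x^*)$.
\end{proposition}

\begin{proof}
Consider the following task. Given a description of a machine $M$ and a point $x\in X_j$, find $\theta(x)$ for $\mathcal D_j(M)$ and decide whether $x=x^*$. If $j$ is too small for the definitions to apply, return $(\varnothing,0)$.

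A single algorithm performs this task, in time polynomial in $j$ for each fixed $M$. Indeed, $\mathcal W(R_j)$ and $\mathcal W(R_j')$ can be written out in polynomial time. The $q$ names in $x$ mention at most $4q$ coordinates, each with an address of length $O(j)$. Whether they form a relation is decided by comparing these addresses, inspecting truth tables of bounded size, and consulting the transition table of $M$ to recognize forbidden sets. The algorithm never runs $M$ and never writes out $\mathcal P_{j+1}(M)$.

By Kleene's recursion theorem there is a machine $M$ that, on input $x$, first writes its own description beside $x$ and then runs this algorithm. The construction in the proof of \cite[Theorem~6.3]{Sip13} has this form, and its first stage takes time polynomial in the length of $x$. So $M$ runs on $X_j$ in time polynomial in $j$.

Choose $j_0$ so that, for all $j\ge j_0$, we have $2^j>qm_j$, the codes fit in $S^{m_j}$, and $M$ halts on $X_j$ in fewer than $2^j-1$ steps. For such $j$ the space-time diagram records the correct answer for every input.
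\end{proof}

Fix this $M$ and drop it from the notation. From now on $j\ge j_0$. Proposition~\ref{prop:wreath} gives isomorphisms
\[
\psi_j\colon U_j\to X_j\wr\bigl(C(U'_{j+1})\times Q_j\times\Gamma\bigr).
\]
Let $\eta_j\colon\Phi\to U_j$ and $\eta'_{j+1}\colon\Phi\to U'_{j+1}$ be given by the names $h_k$. For $u\in\Phi$, the element $\psi_j\eta_j(u)$ is supported at the coordinate $x^*$, and its value there is
\begin{equation}\label{eq:eta}
\bigl(v_{e_0}\eta'_{j+1}(u),\ u[N_j,\Phi],\ 1\bigr).
\end{equation}

\begin{lemma}\label{lem:embed}
We have $\ker\eta_j=N$ and $U'_{j+1}=U_{j+1}$.
\end{lemma}

\begin{proof}
Let $u\in N=[N,\Phi]$. Then $u\in[\langle\!\langle R_i\rangle\!\rangle,\Phi]$ for some $i\ge j$, so $\eta'_{i+1}(u)=1$. Also $u$ is trivial in every $Q_l$. Downward induction using \eqref{eq:eta} gives $\eta_i(u)=1,\dots,\eta_j(u)=1$. Thus $N\le\ker\eta_j$ for all $j$.

In particular, adding $\mathcal W(R_j)$ imposes nothing new on $U_{j+1}$, so $U'_{j+1}=U_{j+1}$. Now \eqref{eq:eta} gives $\ker\eta_j\le N_j\cap\ker\eta_{j+1}$. Hence $\ker\eta_j\le\bigcap_{i\ge j}N_i=N$.
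\end{proof}

So $U_j$ contains a copy $K_j=\eta_j(\Phi)$ of $K$, and we have wreath recursions
\begin{equation}\label{eq:tower}
\psi_j\colon U_j\xrightarrow{\ \cong\ }X_j\wr\bigl(C(U_{j+1})\times Q_j\times\Gamma\bigr).
\end{equation}

\subsection{Finiteness properties and finite quotients}

\begin{proposition}\label{prop:Finfty}
Every $U_j$ is of type $\F_\infty$.
\end{proposition}

\begin{proof}
Every $U_j$ is finitely presented by construction. Suppose they are all of type $\F_n$ for some $n\ge2$. By Proposition~\ref{prop:gain}, each $C(U_{j+1})$ is of type $\F_{n+1}$, and so are $Q_j$ and $\Gamma$. This property passes to finite direct products and to finite index overgroups. By \eqref{eq:tower}, every $U_j$ is of type $\F_{n+1}$.
\end{proof}

Put $\overline U_j=U_j/\Res(U_j)$. The group $C(\overline U_{j+1})$ is residually finite by Proposition~\ref{prop:Crf}, and hence so is $X_j\wr(C(\overline U_{j+1})\times Q_j\times\Gamma)$. Therefore
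\begin{equation}\label{eq:res}
\psi_j(\Res(U_j))\le\bigl(\ker(C(U_{j+1})\to C(\overline U_{j+1}))\times1\times1\bigr)^{X_j}.
\end{equation}

\begin{lemma}\label{lem:Kvisible}
We have $K_j\cap\Res(U_j)=1$.
\end{lemma}

\begin{proof}
Suppose $\eta_j(u)\in\Res(U_j)$. The map $v_{e_0}\colon\overline U_{j+1}\to C(\overline U_{j+1})$ is injective. So \eqref{eq:eta} and \eqref{eq:res} show that $\eta_{j+1}(u)\in\Res(U_{j+1})$ and $\pi_j(uN)=1$. By induction $\pi_i(uN)=1$ for all $i\ge j$, and hence $u\in N$.
\end{proof}

\begin{proposition}\label{prop:rf}
Every $U_j$ is residually finite.
\end{proposition}

\begin{proof}
Let $\Omega_j$ be the union of $K_j$ and the images of all the blocks $\rho_p$ and $n[E]$ of $\mathcal P_j$. Use $\Omega_j$ to measure length in $U_j$, and in $C(U_j)$ as in Section~\ref{sec:C}.

Each name of $\mathcal P_{j+1}\cup\mathcal W(R_j)$ has its image in $\Omega_{j+1}$. So the values of each name of $\mathcal D_j$ have $C(U_{j+1})$-component of length at most $1$. By Proposition~\ref{prop:wreath} and \eqref{eq:eta}, every coordinate of $\psi_j(\omega)$, for $\omega\in\Omega_j$, also has $C(U_{j+1})$-component of length at most $1$. Call $\omega$ \emph{shallow} if it comes from some $\rho_p$, or from some $n[E]$ with $n\in\mathcal G$. For a shallow letter all these components are trivial.

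We prove by induction on $\ell$ that $U_j\to\overline U_j$ is $\ell$-faithful for all $j$. The case $\ell=0$ is trivial. Let $\ell\ge1$, and let $u\in\Res(U_j)$ be a product of at most $\ell$ letters. By \eqref{eq:res}, $\psi_j(u)$ lies in the base group, and its coordinates $u_x$ lie in the kernel of $C(U_{j+1})\to C(\overline U_{j+1})$. Each $u_x$ is a product of one coordinate from each letter.

Suppose first that some letter is shallow. Then every $u_x$ has length at most $\ell-1$. By induction and Proposition~\ref{prop:faithful}, the map $C(U_{j+1})\to C(\overline U_{j+1})$ is $(\ell-1)$-faithful. So every $u_x$ is trivial, and $u=1$.

Now suppose that no letter is shallow. Then each letter comes from some $y_k[E]$, from some $y_{\tau,k}[E]$, or from $K_j$, and so lies in the base group. Fix $x\ne x^*$. Let $\Gamma_x\le\Gamma_0$ be the free factor generated by the $g_k$ and by the $A_\tau$ with $\tau\in\theta(x)$. The blocks $x_1,\dots,x_q$ of $D_j$ satisfy these types, so there is a homomorphism
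\[
\phi_x\colon\Gamma_x\to D_j,\qquad g_k\mapsto x_k,\quad g_{\tau,k}\mapsto x_k.
\]
The $x$-coordinate of every letter lies in the graph of $\phi_x$, which is a subgroup of $D_j\times\Gamma$. Hence $u_x$ lies in this graph. Its $\Gamma$-component is trivial, so $u_x=1$.

At $x^*$, the $D_j$-component of every letter lies in the subgroup generated by the $\widehat h_k$, and the $\Gamma$-component of $u_{x^*}$ is again trivial. Thus $u\in K_j$, and $u=1$ by Lemma~\ref{lem:Kvisible}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already noted that the conditions are necessary. If $H$ is effective, then $H\le K\cong K_{j_0}\le U_{j_0}$ by Lemma~\ref{lem:embed}. The group $U_{j_0}$ is of type $\F_\infty$ by Proposition~\ref{prop:Finfty}, and it is residually finite by Proposition~\ref{prop:rf}.
\end{proof}

\subsection{Consequences}

Theorem~\ref{thm:main} and Lemma~\ref{lem:effective}(1) immediately give the following.

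\begin{corollary}\label{cor:fp}
Every finitely presented residually finite group embeds in a residually finite group of type $\F_\infty$.\qed
\end{corollary}

\begin{corollary}\label{cor:selfsim}
Every finitely generated, recursively presented group that is self-similar or braided self-similar embeds in a group of type $\F_\infty$ acting faithfully on a locally finite rooted tree. This includes all automaton groups, such as the Grigorchuk group, and the braided Grigorchuk group.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:effective}(3) and Theorem~\ref{thm:main}. The overgroup acts faithfully on the coset tree of a descending chain of finite index normal subgroups with trivial intersection. Groups generated by finite automata have solvable word problem \cite{Nek05}, and so does the braided Grigorchuk group \cite[Lemma~1.19]{SZ}. Hence they are recursively presented.
\end{proof}

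\begin{corollary}\label{cor:exotic}
There is a residually finite group of type $\F_\infty$ that contains an infinite finitely generated torsion group and a free abelian group of infinite rank. In particular it is not virtually torsion-free, and its rational cohomological dimension is infinite.
\end{corollary}

\begin{proof}
The group $\Z\wr\Z$ is recursively presented, and its elements are separated by the quotients $(\Z/n)\wr(\Z/n)$. So it is effective. Apply Theorem~\ref{thm:main} to its direct product with the Grigorchuk group.
\end{proof}

\end{document}
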